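# The monodromy conjecture for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every K3 surface over ℂ((t)) has the monodromy property of Halle and Nicaise. More precisely, every pole of its motivic zeta function is the negative of a local exponent of the Picard–Fuchs equation. We also show that the monodromy property fails for smooth proper algebraic spaces of dimension three.

## 1. Introduction

Put k = ℂ, R = k[[t]], K = k((t)), R(d) = k[[t^{1/d}]] and K(d) = k((t^{1/d})). Let Kᵃ = ⋃K(d), with valuation ring Rᵃ and valuation v, where v(t) = 1. Write ε(q) = exp(2πiq). The group Γ = Gal(Kᵃ/K) is topologically generated by the monodromy σ: t^q ↦ ε(q)t^q.

Let 𝓜 be the Grothendieck ring of k-varieties with an action of a finite quotient of Γ, with 𝕃 = [𝔸¹] inverted. By definition, an equivariant affine bundle of rank r over V has class 𝕃^r[V] in this ring.

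Let X be a smooth, proper, geometrically connected K-variety with a volume form ω. An *equivariant weak Néron model* of X⊗K(d) is a smooth separated R(d)-scheme 𝒱 of finite type with generic fibre X⊗K(d), to which the Galois action extends, and with 𝒱(R(d)) = X(K(d)). Set

$$\operatorname{vol}(\mathcal V)=\sum_C [C]\,\mathbb L^{-\operatorname{ord}_C\omega}\in\mathcal M .$$

Here C runs over the Γ-orbits of components of the special fibre, and ord_C(t^{1/d}) = 1. This element z_d is independent of 𝒱 [HN2, 2.2.5]. The *motivic zeta function* is Z_{X,ω}(T) = Σ_{d≥1} z_d T^d.

Following [HN2, 2.3.5], X has the *monodromy property* if there is a finite set S ⊂ ℚ such that

$$Z_{X,\omega}(T)\in\mathcal M\Big[T,\ \frac1{1-\mathbb L^{-a}T^b}\Big]_{(a,b)\in\mathbb Z\times\mathbb Z_{>0},\ a/b\in S}\tag{1}$$

and ε(−α) is an eigenvalue of σ on H^*(X⊗Kᵃ) for every α ∈ S. The poles of the zeta function then lie in −S. Halle and Nicaise asked whether this property always holds. It is the Calabi–Yau analogue of the monodromy conjecture of Igusa and Denef–Loeser.

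### Previous results

Halle and Nicaise proved that the largest pole always gives an eigenvalue. They proved the full property for abelian varieties and for varieties with a Galois-equivariant Kulikov model [HN1, HN2]. In those cases there is only one pole. K3 surfaces can have several poles, and then no such model exists.

Overkamp proved the property for Kummer surfaces [Ov]. Jaspers and Lunardon proved it for K3 surfaces with a triple-point-free model [Ja, Lu1, Lu2], and [Lu2] contains further examples with several poles. The case of an arbitrary K3 surface remained open; see [Lu1, Pa, LN].

### New results

Let θ = t·d/dt act on H²_dR(X/K) by the Gauss–Manin connection. Let P = Σp_jθ^j be the monic operator of least order that annihilates [ω]. Its coefficients lie in R (Lemma 3). The roots of the *indicial polynomial* I(x) = Σp_j(0)x^j are the local exponents of the Picard–Fuchs equation.

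**Theorem A.** *Let X be a smooth, proper, geometrically connected surface over K with a volume form ω. There is a finite set S ⊂ ℚ satisfying (1) such that, for every α ∈ S,*

1. *I(α) = 0;*
2. *ε(−α) is an eigenvalue of σ on H²(X⊗Kᵃ).*

*Moreover, every pole other than the largest is simple. In particular, every K3 surface over K has the monodromy property, and its zeta function has at most 21 poles.*

Statement 1 is an analogue of the *strong* monodromy conjecture, with I in the role of the Bernstein–Sato polynomial. It locates the poles themselves, and not only their classes modulo ℤ.

Pagano [Pa] showed that the monodromy conjecture passes from a surface to its Hilbert schemes of points. Lunardon and Nicaise [LN, §3.4] extended this to birational Calabi–Yau varieties. Theorem A makes both results unconditional for K3 surfaces, in the coefficient rings used in those papers.

The zeta function is also defined for smooth proper algebraic spaces [HN2, §7]. In dimension two these are projective, so Theorem A covers them. In higher dimension the statement is false.

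**Theorem B.** *In every dimension n ≥ 3 there is a smooth, proper, geometrically connected algebraic space over K with a volume form, such that σ acts trivially on its ℚ_ℓ-cohomology and (1) fails for every S ⊂ ℤ.*

These examples are not schemes. We do not settle the question for schemes of dimension at least three.

### Method

Loginov [Log] studies del Pezzo fibrations whose central fibre is a cone. He makes a weighted blow-up of the vertex and a cyclic base change. This replaces the cone by a better fibre with a cyclic action, from which the original family can be recovered.

We apply this construction locally, and repeatedly, at the rational double points of an equivariant minimal model. Each step produces an affine surface, which we call a bubble. We prove that a step adds at most one pole to the zeta function. We then prove that the volume form of the bubble is not exact, which forces this pole to come from a local exponent.

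Several other ideas are borrowed. Descent by fixed loci of Weil restrictions is due to Edixhoven [Ed]. Our cells are modelled on [HK]. Bubble trees of this kind appear in Kähler geometry [dBS]. The use of non-exact residue forms in the monodromy conjecture goes back to Loeser [Loe]; see also [Es].

## 2. Charts and cells

In this section X has any dimension n.

A *model of level N* is a flat quasi-projective R(N)-scheme 𝒰 whose generic fibre is U⊗K(N) for an open subset U ⊂ X, and to which the Galois action extends. Write |𝒰| = 𝒰(Rᵃ) ⊂ X(Kᵃ). The specialization map |𝒰| → 𝒰_k is Γ-equivariant.

We freely replace N by a multiple. This changes neither |𝒰| nor the Γ-variety 𝒰_k.

A function on 𝒰 is *semi-invariant* if it equals t^q h with h ∈ K(X). Its reduction y then satisfies

$$y(\sigma p)=\varepsilon(-q)\,y(p).\tag{2}$$

A model has *weight* α if t^{−α}ω generates its relative dualizing sheaf. A *chart* is a smooth model that has a weight.

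Suppose an automorphism of finite order of a smooth variety has eigenvalues ε(−a_1), …, ε(−a_n) along a fixed component F, with 0 ≤ a_i < 1. We put age(F) = Σa_i.

**Lemma 1.** *Let 𝒰 be a chart of weight α and let d ≥ 1. There is a smooth model 𝒱 of level d with |𝒱| ⊂ |𝒰|, with 𝒱(R(d)) = |𝒰| ∩ X(K(d)), and with*

$$\operatorname{vol}(\mathcal V)=\sum_F[F]\,\mathbb L^{\operatorname{codim}F-\operatorname{age}(F)-d\alpha}.\tag{3}$$

*Here F runs over the Γ-orbits of components of the fixed locus of σ^d in 𝒰_k. All the exponents are integers.*

*Proof.* Take 𝒰 of level N = dh. Put π = t^{1/N} and H = Gal(K(N)/K(d)). Let

𝒱 = (Res_{R(N)/R(d)} 𝒰)^H.

Weil restriction preserves smoothness, and so does taking fixed loci in characteristic zero. The generic fibre of 𝒱 is U⊗K(d), and 𝒱(R(d)) = 𝒰(R(N))^H. The evaluation map 𝒱⊗R(N) → 𝒰 is the identity on generic fibres, so |𝒱| ⊂ |𝒰|.

For 0 ≤ j < h define a k-scheme V_j by V_j(A) = 𝒰(A[π]/π^{j+1})^H. Then V_0 = 𝒰_k^H and V_{h−1} = 𝒱_k. By smoothness, V_j → V_{j−1} is a Γ-equivariant torsor under the pull-back of the vector bundle (T_{𝒰_k}|_{V_0} ⊗ kπ^j)^H. Over F, the ranks for 1 ≤ j < h add up to codim F. So the part of 𝒱_k over F has class [F]𝕃^{codim F}.

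Near a point of F choose relative étale coordinates y_i that are H-eigenvectors. Write y_i = π^{j_i}z_i, with z_i an H-invariant rational function and 0 ≤ j_i < h. By (2), applied over K(d), we have age(F) = Σj_i/h.

The functor (Res −)^H preserves étale maps, so the z_i are étale coordinates on the corresponding open subset of 𝒱. Up to a unit, ω equals

t^α dy_1∧…∧dy_n = t^α π^{Σj_i} dz_1∧…∧dz_n.

Its order is therefore dα + age(F). ∎

Let Δ be the set of rational interior points of an r-dimensional simplex in ℝ^r with rational vertices u_0, …, u_r. For r = 0 it is a point. An *r-cell* is a family of charts (𝒰_u)_{u∈Δ} with the following properties.

* The weight α(u) of 𝒰_u is an affine function of u.
* There is a variety W with an action of 𝕋 = 𝔾_m^r with finite stabilizers, and an automorphism σ_0 of W of finite order that commutes with 𝕋. For each u there is an isomorphism (𝒰_u)_k ≅ W under which σ acts as σ_0ε(u).

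Here ε(u) ∈ 𝕋 is defined coordinatewise. We call the numbers α_i = α(u_i) the *vertex weights*.

**Proposition 2.** *Suppose that X(Kᵃ) is the disjoint union of the sets |𝒰_u| belonging to finitely many cells. Then Z_{X,ω}(T) is a sum of one term for each cell, of the form*

$$\frac{Q(T)}{\prod_{i=0}^r(1-\mathbb L^{-b\alpha_i}T^b)},\qquad Q\in\mathcal M[T],\quad b>0,\quad b\alpha_i\in\mathbb Z .$$

*Proof.* **Step 1: a weak Néron model.** For a given cell choose m > 0 such that σ_0^m = 1 and m kills all stabilizers in 𝕋. If σ^d = σ_0^dε(du) has a fixed point on W, then du ∈ m^{−2}ℤ^r. For each d this leaves finitely many u. Only these charts can contain K(d)-points.

Apply Lemma 1 to these charts. Glue the resulting schemes and X⊗K(d) along their generic fibres. The result is separated. Otherwise the closure of the generic diagonal in some 𝒱×𝒱′, with 𝒱 ≠ 𝒱′, would meet the special fibre. It would then have an Rᵃ-point, although |𝒱| ∩ |𝒱′| = ∅.

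We have obtained an equivariant weak Néron model. So z_d is the sum of the expressions (3) over all charts.

**Step 2: translations do not change classes.** Let F ⊂ W be a subvariety stable under 𝕋 and σ_0. We claim that its class, with σ acting as σ_0ε(u), is independent of u.

By Rosenlicht's theorem and noetherian induction, partition F into stable pieces F′, each a torsor over some base B′ under a quotient of 𝕋 by a finite subgroup. Such a torsor is a tower of complements of zero sections in equivariant line bundles. Hence [F′] = (𝕃−1)^r[B′]. The action on B′ does not depend on u, which proves the claim.

**Step 3: summation.** The contribution of a cell is a sum over the points (d, du) of Λ = ℤ × m^{−2}ℤ^r in the open cone spanned by the vectors (1, u_i). Choose b > 0 such that, for all i, we have bα_i ∈ ℤ and e_i := b(1, u_i) ∈ mℤ × ℤ^r.

Adding e_i to (d, du) does not change the automorphism σ_0^dε(du). By (3) and Step 2, it multiplies the corresponding term by 𝕃^{−bα_i}T^b.

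Every point of Λ in the open cone is uniquely λ + Σn_ie_i, where the n_i are non-negative integers and λ lies in the finite set Λ ∩ Σ(0,1]e_i. Summing the geometric series proves the proposition. ∎

## 3. Weights and periods

Until the end of §6, X is a surface as in Theorem A. It is projective. The next lemma is standard; we recall why it holds over a formal base.

**Lemma 3.** *The coefficients of P lie in R. If α ∈ ℚ and I(α) = 0, then ε(−α) is an eigenvalue of σ on H²(X⊗Kᵃ).*

*Proof.* The surface X is pulled back from a smooth projective family over a smooth complex variety V. The map Spec K → V extends to an arc in a normal crossings compactification of V. Let m_i be the contact orders of this arc with the boundary components.

By [De], the Gauss–Manin connection has a logarithmic extension. At the centre of the arc it has commuting residues A_i, and the local monodromies are simultaneously conjugate to the exp(−2πiA_i). The pull-back to the arc is regular singular with residue A = Σm_iA_i. The operator σ acts as the product of the m_i-th powers of the local monodromies.

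So σ has the eigenvalues of exp(−2πiA). They are roots of unity and their set is stable under complex conjugation, so sign conventions are irrelevant.

The submodule K[θ]·[ω] is also regular singular. Hence p_j ∈ R by Fuchs' criterion. The roots of I are the exponents of this submodule, so they are congruent modulo ℤ to eigenvalues of A. ∎

**Lemma 4.** *Let 𝒰 be a chart of weight α. If the reduction ω̄ of t^{−α}ω is non-zero in H²_dR(𝒰_k), then I(α) = 0.*

*Proof.* Let N be the level, π = t^{1/N} and M = H²_dR(𝒰/R(N)). Since 𝒰 is smooth, M carries a Gauss–Manin operator ∇ lifting d/dπ. This does not require properness [KO]. The operator θ = π∇/N maps M into πM.

Every torsion element of M lies in πM. Indeed, if π^jx = 0 with j ≥ 1, differentiation gives π^{j−1}(x + π∇x/j) = 0, and we conclude by induction on j.

Let x = [t^{−α}ω] ∈ M. Restricting the relation P[ω] = 0 to the generic fibre of 𝒰 shows that Σp_j(θ+α)^j x vanishes in M[1/π]. This element is thus torsion, and lies in πM. It is also congruent to I(α)x modulo πM. Restricting to 𝒰_k gives I(α)[ω̄] = 0. ∎

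## 4. An equivariant Kulikov model with double points

Equivariant Kulikov models need not exist, but they do if rational double points are allowed.

**Proposition 5.** *There are a projective model 𝒳 of X, of some weight α_0, and a finite Γ-stable set Σ ⊂ 𝒳_k such that:*

1. *𝒳_k has a rational double point at each point of Σ;*
2. *𝒳∖Σ is regular, and its special fibre is a reduced strict normal crossings divisor which is a sum of smooth Γ-stable divisors D_i.*

The D_i may be disconnected.

*Proof.* By [KNX, Theorem 2], for some N there is a projective model 𝒳 of level N with the following properties.

* The pair (𝒳, 𝒳_k) is dlt, and 𝒳_k is reduced and semi-log-canonical.
* K_𝒳 is semi-ample.
* Distinct Γ-conjugate components of 𝒳_k are disjoint.

Let s = t^{1/N}. A multiple of K_𝒳 is globally generated, and its sections form a free module of rank one. So this multiple is trivial. Since the fibre is reduced, div(ω) is an integral multiple of 𝒳_k. Thus 𝒳 has a weight α_0, and 𝒳_k is Gorenstein.

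By [KSB, Theorem 4.21], a singular point of a Gorenstein semi-log-canonical surface is a rational double point, a point xy = 0, a pinch point, a simple elliptic point, a cusp or a degenerate cusp.

Points of the last three kinds are log canonical centres of 𝒳_k, hence of (𝒳, 𝒳_k) by adjunction. Double curves are log canonical centres too. A dlt pair has strict normal crossings at the generic point of each such centre. In particular each double curve lies on two distinct components, which excludes pinch points.

So, apart from smooth points and rational double points of the fibre, 𝒳 has one of the formal local forms

xy = s·φ(z,s), or xyz = s.

The first form comes from the Morse lemma with parameters. In it φ(z,0) is not identically zero, because 𝒳 is regular at the generic point of each double curve.

Make the base change s = π², and blow up the reduced union of the double curves. This operation is Γ-equivariant.

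*First form.* The centre is (x, y, π). The π-chart is x′y′ = φ(z, π²). Its special fibre is smooth apart from at most one point of type A. The x-chart is regular, with coordinates x, z and π′ = π/x, and π = xπ′. The y-chart is symmetric.

*Second form.* The centre is (xy, yz, zx, π). The π-chart has coordinates a = yz/π, b = zx/π and c = xy/π, with x = bc, y = ca, z = ab and π = abc. The xy-chart has coordinates x, y and w = π/(xy), with z = xyw² and π = xyw. The remaining charts are symmetric.

The generators dlog x ∧ dz and dlog x ∧ dlog y of the dualizing sheaves pull back to generators in all these charts. So the new model still has weight α_0.

For the D_i take the strict transforms of the Γ-orbits of components, together with the exceptional divisor over the intersection of each pair of orbits. The charts show that distinct local branches belong to distinct D_i. ∎

**Lemma 6.** *The set |𝒳∖Σ| is partitioned by finitely many cells, all of whose charts have weight α_0. Moreover I(α_0) = 0.*

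*Proof.* Let N now be the level of this model, and let s = t^{1/N}. Fix a set J of r+1 indices. Remove Σ and the divisors D_i with i ∉ J. Let D_J be what remains of ⋂_{i∈J}D_i.

Take positive rationals (u_i)_{i∈J} with sum 1/N, and raise the level so that the t^{u_i} are defined. Let 𝒰_u be the relative spectrum of the subalgebra of 𝒪[1/t] generated by the sheaves t^{−u_i}𝓘_i, where 𝓘_i is the pull-back of the ideal of D_i.

Near D_J, the scheme 𝒳 is étale over {∏x_i = s} × 𝔸^{2−r}. In the coordinates y_i = t^{−u_i}x_i, the scheme 𝒰_u is étale over {∏y_i = 1} × 𝔸^{2−r}. So 𝒰_u is a chart of weight α_0. Its points are those that specialize to D_J and satisfy v(x_i) = u_i. As J and u vary, these sets partition |𝒳∖Σ|.

The special fibre W of 𝒰_u consists of the tuples of normal vectors to the D_i along D_J on which the leading term of s equals 1. It does not depend on u. It is a torsor over D_J under 𝕋 = {∏λ_i = 1} ≅ 𝔾_m^r. Since y_i = t^{−u_i}x_i, the actions of σ for u and u′ differ by ε(u−u′) ∈ 𝕋. After choosing an origin in the simplex, we obtain an r-cell.

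To prove that I(α_0) = 0, we check the hypothesis of Lemma 4.

Suppose first that 𝒳_k has double curves. Choose J of maximal size with D_J ≠ ∅. Then D_J is smooth and projective, and

ω̄ = dlog y_1 ∧ … ∧ dlog y_r ∧ η,

where η is a nowhere vanishing form of top degree on D_J. Integration along the compact tori in the fibres sends [ω̄] to ±(2πi)^r[η], which is non-zero.

Otherwise 𝒳_k is a projective surface with rational double points. Then ω̄ extends to a non-zero holomorphic 2-form on its minimal resolution. The kernel of restriction from H² of the resolution to H²(𝒳_k∖Σ) is spanned by the classes of the exceptional curves. These have type (1,1), so [ω̄] ≠ 0 on 𝒳_k∖Σ. ∎

## 5. Rescaling at a singular point

The next lemma is the local form of "weighted blow-up and base change". We state it in any dimension, for use in §7.

Let 𝒳 be a model of level N and weight α. Let p ∈ 𝒳_k be a closed point, with orbit O. Suppose we have semi-invariant functions x_0, …, x_n on a Γ-stable affine neighbourhood Spec B of O, such that

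Ô_{𝒳,p} = R(N)[[x_0, …, x_n]]/(Φ).

Give the variables positive integer degrees w_i. Assume that for some integer δ > 0 and some rational ρ > 0:

(∗) The series t^{−ρδ}Φ(t^{ρw_0}y_0, …, t^{ρw_n}y_n) has coefficients in Rᵃ. If g(y) is its reduction, then the degree δ part f of g has an isolated singularity at the origin.

Note that g is a polynomial of degree δ. Put κ = Σw_i − δ.

**Lemma 7.** *The set of points of |𝒳| that specialize to O is partitioned by:*

* *a 1-cell indexed by 0 < u < ρ, with weights α + κu, whose variety W is a disjoint union of copies of {f = 0}∖{0};*
* *a model ℬ of weight α + κρ, whose special fibre is a disjoint union of copies of Y = {g = 0}.*

*On each copy of Y, the form t^{−α−κρ}ω reduces to a non-zero constant multiple of ω_Y = Res(dy_0∧…∧dy_n / g).*

We call ℬ the *bubble*.

*Proof.* Shrink Spec B so that t^{1/N} and the x_i cut out the reduced scheme O. For rational 0 < u ≤ ρ, raise the level to some N′ and put π = t^{1/N′}. Let B_u ⊂ B⊗K(N′) be generated over B⊗R(N′) by the functions y_i = t^{−uw_i}x_i. Then Spec B_u is a model. Its points are those that specialize to O and satisfy min_i v(x_i)/w_i ≥ u.

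Put Φ_u = t^{−uδ}Φ. A term c·x^I of Φ gives a term of Φ_u, in the variables y, whose coefficient has valuation v(c) + u(deg x^I − δ). This expression is affine in u, and is non-negative at u = 0 and at u = ρ. So Φ_u reduces to f for u < ρ, and to g for u = ρ.

Completion at p is flat, so we may use it to compute the special fibre. The ring

C = R(N′)[[x]][y]/(x_i − t^{uw_i}y_i)

has no π-torsion, and C/π = k[y]. The element Φ_u lies in C and has non-zero reduction. So C/(Φ_u) has no π-torsion either, and it is the base change of B_u. Hence the special fibre over p is {f = 0} or {g = 0}. The other points of O are conjugate to p.

Near p, the form t^{−α}ω is a unit times

Res(dx/Φ) = t^{κu} Res(dy/Φ_u).

This gives the weights and the last assertion.

Let ℬ = Spec B_ρ. For u < ρ, let 𝒰_u be the smooth locus of Spec B_u over R(N′). Then |𝒰_u| is defined by min_i v(x_i)/w_i = u, which gives the partition.

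The special fibre W ⊂ O × 𝔸^{n+1} of 𝒰_u is independent of u. The group 𝔾_m acts on it with weights w_i and finite stabilizers. If x_i ∈ t^{q_i}K(X), then by (2) the monodromy acts by

(o, y_i) ↦ (σo, ε(uw_i − q_i)y_i).

This has the form σ_0ε(u), so the 𝒰_u form a cell. ∎

We return to surfaces.

**Lemma 8.** *Suppose that p is a rational double point of 𝒳_k. Then one can choose coordinates satisfying (∗), with κ > 0, such that f defines the singularity (𝒳_k, p) and*

g = f + Σc_jm_j, *with (c_j) ≠ 0.*

*Here the m_j are monomials of degree less than δ that form a basis of k[y]/(∂f).*

*Proof.* Let s = t^{1/N}, and let H ⊂ Gal(K(N)/K) be the stabilizer of p.

Write Ô_{𝒳_k,p} = k[[a,b]]^G with G ⊂ SL_2 finite. The punctured spectrum of k[[a,b]] is the universal cover of the punctured singularity. So the elements of H lift to automorphisms of k[[a,b]], and the lifts form a finite group containing G. Linearize this group by averaging.

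Then H preserves the grading of k[a,b]^G. Choose homogeneous generators x_0, x_1, x_2 of this ring that are H-eigenvectors. Their relation f is homogeneous and is an H-eigenvector. We have κ = 2, the degree of da∧db. The top degree of k[x]/(∂f) is Σ(δ − 2w_i) = δ − 2κ, which is less than δ.

Lift the x_i to H-eigenvectors in Ô_{𝒳,p}. By flatness this ring is k[[x,s]]/(Φ), where Φ is an H-eigenvector lifting f. We claim that after an H-equivariant change of coordinates

$$\Phi=f+\sum a_j(s)\,m_j,\qquad a_j(0)=0.\tag{4}$$

Suppose (4) holds modulo s^l, with l ≥ 1. Write the next term as s^l(Σγ_jm_j + Σb_i∂_if), where γ_j ∈ k. By projecting to eigenspaces, we may assume that s^lb_i has the same character as x_i. The substitution x_i ↦ x_i − s^lb_i then gives (4) modulo s^{l+1}. These substitutions converge, which proves the claim.

The a_j are not all zero, since otherwise the generic fibre would be singular at x = 0. Put

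ρ = min_j v(a_j)/(δ − deg m_j).

Then (∗) holds, and g has the stated form.

It remains to make the coordinates algebraic. Condition (∗) and the polynomial g are unchanged if we alter the x_i by elements of a sufficiently high power 𝔪_p^l. Extend the character of x_i from H to Gal(K(N)/K). The jet of x_i then extends to an eigenvector in ∏_{o∈O} B/𝔪_o^l. This lifts to an eigenvector in B, which is a semi-invariant function. ∎

Part 2 of the next lemma is a form of a known property of the period map of a simple singularity; compare [Loo]. We give a direct proof that covers singular Y.

**Lemma 9.** *Let Y = {g = 0} be as in Lemma 8, with smooth locus Y°.*

1. *The singular points of Y are rational double points. The sum of their Tjurina numbers is less than the Tjurina number τ of f.*
2. *The class of ω_Y in H²_dR(Y°) is non-zero.*

*Proof.* **Part 1.** The leading forms ∂_if of the ∂_ig form a regular sequence. So the m_j are also a basis of k[y]/(∂g), which thus has dimension τ. In this ring

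δg = δg − Σw_iy_i∂_ig = Σ(δ − deg m_j)c_jm_j ≠ 0.

Hence dim k[y]/(g, ∂g) < τ.

Weighted scaling identifies Y with arbitrarily small deformations of {f = 0}, and moves its singular points arbitrarily close to the origin. Small deformations of a rational double point have only rational double points.

**Part 2.** Suppose that the class is zero. We will deduce that Y ≅ {f = 0}, contradicting Part 1.

Consider the spectral sequence E_1^{pq} = H^q(Y°, Ω^p). Since Y is affine, H¹(Y°, Ω^p) is the sum of the local cohomology groups H²_0(k², Ω^p)^{G′} over the singular points k²/G′ of Y. The differential d is injective on

H²_0(k², 𝒪) = a^{−1}b^{−1}k[a^{−1}, b^{−1}].

So E_2^{0,1} = 0, and E_2^{2,0} injects into H²_dR(Y°). Therefore κω_Y = dη for a regular 1-form η on Y°.

Write η = ι_ξω_Y. Since Y is normal, ξ is a derivation of A = 𝒪(Y). Its Lie derivative satisfies L_ξω_Y = κω_Y. In terms of the Poisson bracket defined by da∧db = {a,b}ω_Y, this says

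$$\{\xi a,b\}+\{a,\xi b\}-\xi\{a,b\}=\kappa\{a,b\}.\tag{5}$$

Filter A by weighted degree. Then gr A = A_0 := k[y]/(f). Up to sign, the bracket is the Jacobian determinant of (g, a, b). So it lowers the filtration by κ, and induces on A_0 the bracket of ω_0 = Res(dy/f). Let E be the Euler derivation of A_0. It satisfies L_Eω_0 = κω_0.

Let ζ be a homogeneous derivation of A_0 of degree e ≥ 0 that preserves ω_0. Then ι_ζω_0 is a closed 1-form of weight e + κ > 0. By Cartan's formula it equals dφ, where φ = ι_Eι_ζω_0/(e+κ). By normality φ ∈ A_0. Lift φ to an element φ̃ ∈ A of degree at most e + κ. Then one of ±{φ̃, ·} preserves ω_Y, raises degrees by at most e, and induces ζ.

Now choose e ≥ 0 such that ξ raises degrees by at most e. Let ξ_e be the induced derivation of A_0 of degree e.

If e > 0, the leading terms of (5) show that ξ_e preserves ω_0. Subtracting the lift just constructed lowers e and preserves (5). So we may assume e = 0. Then (5) shows that ξ_0 − E preserves ω_0. One more subtraction gives ξ_0 = E.

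Thus ξ preserves the finite-dimensional steps of the filtration, and acts on gr_jA as multiplication by j. It is therefore diagonalizable. Its eigenspaces form a grading of the algebra A that splits the filtration. So A ≅ A_0, which is the required contradiction. ∎

## 6. Proof of Theorem A

Take the model 𝒳 of Proposition 5. It is proper, so |𝒳| = X(Kᵃ). Lemma 6 partitions |𝒳∖Σ| into cells of constant weight α_0.

Apply Lemmas 8 and 7 to each Γ-orbit in Σ. Each orbit gives a 1-cell and a bubble. The smooth locus of the bubble is a 0-cell. By Lemma 9(1), the special fibre of the bubble has only rational double points, of smaller Tjurina number. Repeat the construction at each orbit of these points. The process terminates, and partitions X(Kᵃ) into finitely many cells.

Let S consist of α_0 and the weights of all the bubbles. Every vertex weight lies in S, so Proposition 2 gives (1).

We have I(α_0) = 0 by Lemma 6. If α is the weight of a bubble, then I(α) = 0 by Lemmas 9(2) and 4. This proves statement 1, and Lemma 3 gives statement 2.

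Since κρ > 0 at each step, α_0 is the least element of S, and the two vertex weights of each 1-cell from Lemma 7 are distinct. So a weight α ≠ α_0 occurs at most once in each denominator of Proposition 2. Hence every pole other than the largest is simple.

Finally, suppose that X is a K3 surface. The class [ω] and all its derivatives are orthogonal to an ample class, because that class is horizontal. So P has order at most 21, and |S| ≤ 21. ∎

## 7. Proof of Theorem B

We construct a threefold for which the analogue of Lemma 9(2) fails.

### The example

Let a, b, c be general forms of degrees 6, 16, 7 on ℙ², with coordinates (v:z:w). Let 𝒳 → ℙ²_R be the projective Weierstrass fibration

$$y^2=x^3+ax^2+bz^2+c\,w\,(w^5-t^2v^5)^2,$$

where x and y are fibre coordinates on 𝒪(6) and 𝒪(9). Its fundamental line bundle is 𝒪(3) = −K_{ℙ²}. So the dualizing sheaf of 𝒳 over R is trivial. Let ω be a generator.

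The family is smooth along the section at infinity. By Bertini's theorem, 𝒳_k is smooth away from the point p = {x = y = z = w = 0}.

Put v = 1. Divide the equation by −c, extract square roots of units and factor the quadratic part in x and y. On an étale neighbourhood of p the equation becomes

$$x'y'=z'^2-w(w^5-t^2)^2.\tag{6}$$

So the generic fibre X has exactly five geometric singular points. They are nodes, given by x′ = y′ = z′ = 0 and w⁵ = t². They form a single closed point, with residue field K(5).

At this closed point w = t^{2/5} is a square. So √w exists in the henselian local ring. There we blow up the ideal

(x′, z′ − √w·(w⁵ − t²)),

and we glue the result to the smooth locus of X. This gives a small resolution X̃ → X. It is a smooth proper algebraic space over K, with volume form ω.

### The monodromy is trivial

Let Y = {x′y′ = z′² − w(w⁵−1)²}. Let Ỹ be any small resolution of its five nodes.

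The curve C = {z′² = w(w⁵−1)²} is irreducible, has five nodes, and has normalization 𝔸¹. So [C] = 𝕃 − 5. Forgetting group actions from now on, we find

[Ỹ] = (𝕃−1)𝕃² + 𝕃[C] + 5𝕃 = 𝕃³.

We claim that Ỹ is ℚ-acyclic. In the smooth locus Y°, the divisor x′ = 0 is irreducible and principal, and its complement is 𝔾_m × 𝔸². The Gysin sequence gives H¹(Y°) = H²(Y°) = 0. The exceptional curves have complex codimension two, so H¹(Ỹ) = H²(Ỹ) = 0 as well.

Since Y is affine and the exceptional locus is a curve, H^j(Ỹ) = 0 for j ≥ 4. Finally χ(Ỹ) = 1 gives H³(Ỹ) = 0. This proves the claim.

The construction of X̃ uses only algebraic power series. So its monodromy is that of a complex analytic family X̃_t over a small punctured disc.

Equation (6) is weighted homogeneous, with weights (11, 11, 11, 2, 5) for (x′, y′, z′, w, t). So the inverse image in X̃_t of the Milnor fibre at p is homotopy equivalent to some Ỹ, and is ℚ-acyclic. At every other point of 𝒳_k the family is smooth.

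Hence the specialization map H^*(𝒳_k, ℚ) → H^*(X̃_t, ℚ) is an isomorphism. Its image is invariant under monodromy, so the monodromy is trivial.

### The zeta function has a non-integral pole

Condition (∗) holds at p for the invariant coordinates (x, y, z, w), with degrees (11, 11, 11, 2), δ = 22 and ρ = 1/5. Thus κ = 13. The proof of Lemma 7 applies unchanged to the nodal threefold X. Its charts 𝒰_u are smooth, so they avoid the nodes.

The bubble ℬ has level 5, weight 13/5 and special fibre Y. By (6), it is étale locally Y × Spec R(5). So our small resolution extends along its five nodal sections. This gives a smooth algebraic space ℬ̃, proper over ℬ, with special fibre Ỹ.

Let d = 5m. As in Step 1 of Proposition 2, we glue a weak Néron model of X̃⊗K(d) from the smooth locus of 𝒳, from ℬ̃, and from the schemes that Lemma 1 attaches to the 𝒰_u. Writing r = du, we get

$$z_{5m}=[\mathcal X_k\smallsetminus p]+\sum_{0<r<m}\beta_r+\mathbb L^{3-13m}.$$

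Here β_r is the expression (3), with dα = 13r, for the action of ε(r) on

W = {x′y′ = z′² − w^{11}}∖{0}.

We use this expression to define β_0 too. Then β_{r+1} = 𝕃^{−13}β_r and β_0 = [W] = 𝕃³ − 1.

For 0 < r < 1 there are fixed points only when r = j/11. The fixed locus is then {w = 0}. It has class 𝕃² − 1, codimension one and age ⌈2r⌉ − 2r. So

β_{j/11} = (𝕃² − 1)𝕃^{1−j−⌈2j/11⌉}.

Summing over 1 ≤ j ≤ 10 gives 𝕃 + 1 − 𝕃^{−4} + 𝕃^{−6} − 𝕃^{−10} − 𝕃^{−11}. Therefore

$$z_{5m+5}-z_{5m}=\mathbb L^{-13m}\Big(\sum_{0\le r<1}\beta_r+\mathbb L^{-10}-\mathbb L^3\Big)=\mathbb L^{1-13m}(1-\mathbb L^{-5})(1+\mathbb L^{-7}).\tag{7}$$

Apply the virtual Poincaré polynomial, which sends 𝕃 to q². Suppose that (1) held with S ⊂ ℤ. By partial fractions over ℂ(q), for large m the left side of (7) would be a linear combination of sequences m^i(ζq^{10j})^m, with j ∈ ℤ and ζ a root of unity.

The right side is a non-zero multiple of (q^{−26})^m. These sequences are linearly independent, because 10 does not divide 26. This contradiction proves the theorem for n = 3. The offending pole is −13/5.

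For n > 3, take the product of X̃ with n − 3 constant elliptic curves. The monodromy remains trivial, and each z_d is multiplied by a fixed class with non-zero Poincaré polynomial. ∎
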